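\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}

\begin{document}
\parindent 0pc
\parskip 6pt

\title[An $h$-principle for $-\Delta u=u^p$]{An $h$-principle for positive solutions to\\ $-\Delta u=u^p$\\ in $\R^4$, in half-spaces and in slabs}
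\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study positive classical solutions of the Lane--Emden equation in $\R^4$, and in four-dimensional half-spaces and slabs with zero Dirichlet data, with no condition at infinity. For all $p$ in an interval $(p_0,5)$ we determine the closure of the set of solutions in $L^1_{loc}$: it consists of all nonnegative supersolutions. Hence every property of solutions that is stable under this convergence already follows from the inequality $-\Delta v\ge v^p$. In particular, the monotonicity, symmetry and Liouville theorems known in half-planes and strips fail for these exponents in every dimension $N\ge4$. The proof replaces the defect $-\Delta v-v^p$ by arrays of thin periodic filaments.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the set of all solutions $u\in C^2(\overline\Omega)$ of
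\begin{equation}\label{P}
\begin{cases}
-\Delta u=u^p & \text{in }\Omega,\\
\quad u>0 & \text{in }\Omega,\\
\quad u=0 & \text{on }\pa\Omega,
\end{cases}
\end{equation}
where $p>1$ and $\Omega=\R^{N-1}\times I$, with $I=\R$, $I=(0,+\infty)$ or $I=(0,\pi)$. Thus $\Omega$ is the whole space, a half-space or a slab. Nothing is assumed about the behaviour of $u$ at infinity.

In the plane the absence of such an assumption does no harm. Building on \cite{BCN,DS,FS0}, Farina and Sciunzi proved the following by rotating and sliding lines.

\begin{thm}[\cite{FS}]\label{T:FS}
Let $f$ be locally Lipschitz continuous on $[0,+\infty)$. A positive solution of $-\Delta u=f(u)$, of class $C^2$ up to the boundary and with zero Dirichlet data, is strictly increasing in $x_2$ if the domain is $\R\times(0,+\infty)$, and is symmetric about the middle line if the domain is a strip. Moreover, \eqref{P} has no solution in the half-plane.
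\end{thm}

The question left open in \cite{FS} is what happens in higher dimensions. Much is now known under additional hypotheses. The conjecture of Berestycki, Caffarelli and Nirenberg on bounded solutions in a half-space has been proved by Qian, Wang and Wei \cite{QWW} and by Huang, Zhou and Zou \cite{HZZ}. Monotonicity holds when $f$ is globally Lipschitz continuous or $u$ is bounded on slabs \cite{BCN,QWW,HZZ}; see also \cite{SV}. In a half-space, \eqref{P} has no solution for $p\le\frac{N+2}{N-2}$ \cite{GS}. For larger $p$ it has no solution which is bounded \cite{Da1,Fa,CLZ}, monotone or bounded on slabs \cite{DSS}, or stable outside a compact set \cite{DFP}. Whether every solution is monotone, and hence whether there is any, is recorded as open in \cite{LS}. In $\R^4$ and for $3<p<5$, solutions with $u=O(|x|^{-2/(p-1)})$ are radial \cite{Zou}.

We show that, once all such hypotheses are dropped, the equation can be no more rigid than the corresponding inequality. By a \emph{supersolution} we mean a function $v\in L^p_{loc}(\Omega)$ such that $v\ge0$ and $-\Delta v\ge v^p$ in the sense of distributions. No boundary condition is imposed on it.

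\begin{thm}\label{T:main}
There is $p_0\in(3,5)$ with the following property. Let $N=4$, let $p\in(p_0,5)$, and let $\Omega$ be the whole space, a half-space or a slab. Then a function $v$ is the limit in $L^1_{loc}(\Omega)$ of a sequence of solutions of \eqref{P} if and only if it is a supersolution.
\end{thm}

A regular supersolution can be approximated globally, and uniformly on a region where it already solves the equation. We write $B_s=\{|x|<s\}$ and we call
\[
\cD(v):=-\Delta v-v_+^p
\]
the \emph{defect} of $v$.

\begin{thm}\label{T:rel}
Let $N,p,\Omega$ be as in Theorem \ref{T:main} and let $s\ge0$. Let $v\in C^2(\overline\Omega)$ be a supersolution with $v=0$ on $\pa\Omega$. Assume that $\cD(v)=0$ in $\Omega\cap B_{2s}$, and that $\cD(v)>0$ on $\overline\Omega$ outside a bounded set. Then for every $\eta>0$ there is a solution $u$ of \eqref{P} with
\[
\|u-v\|_{L^1(\Omega)}+\|u-v\|_{L^\infty(\Omega\cap B_s)}<\eta .
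\]
\end{thm}

Here are two consequences of Theorem \ref{T:main}.

\begin{cor}\label{C:half}
Let $N\ge4$ and $p\in(p_0,5)$.
\begin{itemize}
\item[i)] Problem \eqref{P} has solutions in the half-space. For every $c>0$ it has one such that $\pa_{x_N}u$ changes sign in $\{0<x_N<c\}$.
\item[ii)] In the slab it has solutions which are not symmetric about the middle hyperplane.
\end{itemize}
\end{cor}

A test function argument bounds $\int_Bu^p$, on any ball $B\Subset\Omega$, by a constant independent of the solution. This estimate cannot be improved at all.

\begin{cor}\label{C:int}
Let $N,p,\Omega$ be as in Theorem \ref{T:main}. Let $\Theta\ge0$ be continuous with $\Theta(t)/t^p\to+\infty$ as $t\to+\infty$. Then, on every ball $B\Subset\Omega$, the integral $\int_B\Theta(u)$ is unbounded over the solutions of \eqref{P}.
\end{cor}

\begin{rem}
By the $L^p$ bound, the convergence $u_j\to v$ in Theorem \ref{T:main} holds in $L^q_{loc}$ for all $q<p$. Moreover $u_j^p\rightharpoonup v^p+\cD(v)$ as measures. So every measure $\mu\ge0$ for which $-\Delta v=v^p+\mu$ has a nonnegative solution is the concentration measure of a sequence of solutions of \eqref{P}. Nothing of this kind can happen for subcritical $p$, because of the universal pointwise bounds of \cite{PQS}.
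\end{rem}

Let us describe the proof. Set $\alpha=2/(p-1)$. For $p$ slightly below $5$ there is a solution $W(t,y)$ on $\R\times\R^3$ which is periodic in $t$ and decays like $1/|y|$. Its rescaling $\ell^{-\alpha}W(\cdot/\ell)$ is a \emph{filament}, whose mass $\int u^p$ per unit length is of order $\ell^{1-\alpha}$ and whose energy per unit length is of order $\ell^{1-2\alpha}$. Since $\frac12<\alpha<1$, thin filaments are very light and very stiff. A large number of parallel filaments therefore stays almost straight in any given background, and acts on it as a source which is constant along the filaments. Such an array can take the place of any defect which is constant in one direction.

A localized defect requires filaments whose mass varies along their length, and these must be held in place by additional sources. We choose these sources constant in transversal directions, so that the first step applies to them. We also let a whole row of filaments share the principal source, so that the total additional mass is negligible. This removes the defect from any bounded region, and an exhaustion argument concludes.

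Several ingredients have a history. Obtaining partially periodic solutions by bifurcation from a lower dimensional ground state is due to Dancer \cite{Da2}; see \cite{Luo} for a variational approach. Concentration along curves near the exponent $\frac{N+1}{N-3}$ was studied by del Pino, Musso and Pacard \cite{DMP}. A resonant mode like the one met below occurs there and in \cite{MM}. The extra term produced by many thin objects recalls the one of Cioranescu and Murat \cite{CM}. Removing a defect one direction at a time is Nash's scheme \cite{Na}, and the form of Theorem \ref{T:main} is that of Burnett's conjecture for the Einstein equations \cite{Bu}.

The number $p_0$ comes from a local bifurcation and is not explicit. For $N\ge5$ our results apply only to supersolutions depending on four variables. The closure of the set of solutions for other exponents, and the full statement for $N\ge5$, are not settled here.

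\section{Notation and preliminary results}\label{S:2}

From now on $N=4$. Points of the model space are written $X=(t,y)\in\R\times\R^3$. \emph{Radial} means radial in $y$, and \emph{periodic} means $1$-periodic in $t$. We put $\jy=(1+|y|^2)^{1/2}$ and denote by $\|\cdot\|$ the supremum norm, or the norm of an operator. We fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$.

Let $\Gamma(X)=(4\pi^2|X|^2)^{-1}$ and $K\rho=\Gamma*\rho$. Since $\int\Gamma\,dt=(4\pi|y|)^{-1}$, for $R\ge1$ we have
\begin{equation}\label{pot}
\begin{aligned}
&K\jy^{-\nu}\le C\quad(\nu>2), && K(\one_{|y|>R}\jy^{-\nu})\le CR^{2-\nu}\quad(\nu>2),\\
&K\jy^{-\nu}\le C\jy^{-1}\quad(\nu>3),\quad && K(\one_{|y|\le R}\jy^{-\nu})\le CR^{2-\nu}\quad(0\le\nu<2).
\end{aligned}
\end{equation}

Let $\cC=[-\frac12,\frac12)\times\R^3$, $\tau f(t,y)=f(t+1,y)$ and $\delta=\tau-1$. The integer translates of $\cC$ are called \emph{cells}. We identify a function $f$ with the sequence $f_n=\tau^nf|_{\cC}$, and a sequence of numbers with a step function of $t$. An operator $(\mathcal Af)_n=\sum_j\mathcal A_jf_{n+j}$ has the \emph{symbol} $\hat{\mathcal A}(\xi)=\sum_j\mathcal A_je^{ij\xi}$. For instance, $\hat K(\xi)$ has the kernel $\sum_je^{ij\xi}\Gamma(t-t'-j,y-y')$.

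Let $\frac92<p\le5$ and let $W$ be a periodic function comparable to $\jy^{-1}$. Put
\[
V=pW^{p-1}\in L^1(\cC),\qquad T=1-KV,\qquad H=L^2(\cC,V\,dX),
\]
and let $\langle\cdot,\cdot\rangle$ be the scalar product of $H$. We shall use three facts.

(a) We have $\hat K(\xi)=e^{i\xi t}G_\xi e^{-i\xi t}$, where $G_\xi$ acts on the $n$-th Fourier mode in $t$ as $(-\Delta_y+(\xi+2\pi n)^2)^{-1}$. On the modes $n\ne0$ this is a bounded operator on $L^2(\cC)$, analytic in $\xi\in[-\pi,\pi]$. On the mode $n=0$ its kernel is $e^{-|\xi||y-y'|}/(4\pi|y-y'|)$. Multiplied on both sides by $\jy^{-7/4}\in L^2(\R^3)$, this kernel is of class $C^1$ on $[0,\pi]$ in the Hilbert--Schmidt norm. Hence $\hat T(\xi)$ is a self-adjoint compact perturbation of the identity on $H$, of class $C^1$ on $[0,\pi]$. As $\hat T(-\xi)$ is its complex conjugate, $\hat T$ is Lipschitz continuous on the circle.

(b) If $\sup_n\|\phi_n\|_H<\infty$, then $V\phi$ is bounded in $L^1\cap L^2$ on each cell. Two applications of Young's inequality show that $(KV)^2\phi$ is bounded. Since $\phi=T\phi+KVT\phi+(KV)^2\phi$,
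\begin{equation}\label{boot}
\|\phi\|\le C\big(\|T\phi\|+\sup_n\|\phi_n\|_H\big).
\end{equation}
In particular the elements of $\ker\hat T(\xi)$ are continuous and $O(\jy^{-1})$.

(c) If $|\rho|\le C\jy^{1-p}$, then $\hat K(\xi)\rho$ is a smooth function of $\xi\notin2\pi\mathbb Z$ with values in the bounded continuous functions on $\overline\cC$. This follows by summation by parts, because the $r$-th differences in $j$ of $\Gamma(t-t'-j,y-y')$ are $O(|j|^{-2-r})$, uniformly on $\cC\times\cC$.

\begin{prop}[The periodic solution]\label{P:W}
There is $p_0<5$ such that, for $p\in(p_0,5)$, the equation $W=KW^p$ has a periodic radial solution, even in $t$ and comparable to $\jy^{-1}$, with the following properties.
\begin{itemize}
\item[i)] With $J=\int_\cC W^{p+1}$, we have $\int_\cC(\pa_tW)^2=\frac{5-p}{2(p+1)}J$.
\item[ii)] $\ker\hat T(0)$ is spanned by the four first derivatives of $W$.
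\item[iii)] $\hat T(\xi)$ is invertible for $\xi\in(0,\pi]$, with at most one exception $\xi_*\in(0,\pi)$. There the kernel is spanned by one radial function $Z$, and $\langle\hat T'(\xi_*)Z,Z\rangle>0$.
\end{itemize}
\end{prop}

\begin{proof}
Let $U$ be a positive radial solution of $-\Delta U=U^5$ in $\R^3$. Put $U_\lambda=\lambda^{1/2}U(\lambda y)$ and $\dot U=\pa_\lambda U_\lambda|_{\lambda=1}$. It is classical (see \cite{BE}) that $-\Delta-5U^4$ has exactly one negative eigenvalue, with a positive, radial, exponentially decaying eigenfunction $\varphi$, and that its null solutions vanishing at infinity are spanned by $\dot U$ and the $\pa_{y_i}U$. We dilate $U$ so that the negative eigenvalue is $-4\pi^2$. For $(W,p)=(U,5)$, separation of variables then shows that $\hat T(\xi)$ is invertible for $0<\xi\le\pi$, and that $\ker\hat T(0)$ is spanned by
\[
\dot U,\qquad \pa_{y_i}U,\qquad \varphi_c=\varphi\cos2\pi t,\qquad \varphi\sin2\pi t .
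\]

\emph{Step 1: existence.} Let $\mathcal Y$ be the space of continuous periodic radial functions, even in $t$, with norm $\|w/U\|$. The map $(w,p)\mapsto w-Kw^p\in\mathcal Y$ is analytic near $(U,5)$. Its derivative in $w$ at this point has index zero, kernel spanned by $\dot U,\varphi_c$, and range $\mathcal Y'$ equal to their orthogonal complement for $\langle\cdot,\cdot\rangle$. Write $w=U_\lambda+s\varphi_c+w'$ with $w'\in\mathcal Y'$, and solve the $\mathcal Y'$ component of the equation for $w'=w'(\lambda,s,p)$. Then $w'(\lambda,0,5)=0$ and $\pa_sw'(1,0,5)=0$. By the symmetry $t\mapsto t+\frac12$, the components along $\dot U$ and $\varphi_c$ take the form $h_1=0$ and $sh_2=0$, with $h_1,h_2$ analytic and even in $s$. We have $h_1(\lambda,0,5)=0$ and $h_2(1,0,5)=0$. At $(1,0,5)$,
\begin{align*}
\pa_ph_1&=-\int U^5\dot U\log U=-\frac1{12}\int U^6,\\
\pa_\lambda h_2&=-10\int U^3\dot U\varphi^2=-4\pi^2\int\varphi^2 .
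\end{align*}
The first value follows by differentiating $\int U^q\dot U=(\frac12-\frac3{q+1})\int U^{q+1}$ at $q=5$. The second follows by differentiating the eigenvalue $-4\pi^2\lambda^2$ of $-\Delta-5U_\lambda^4$. Hence $\{h_1=h_2=0\}$ is a regular analytic curve $(\lambda(s),s,p(s))$ with $\lambda,p$ even. It gives solutions $W=U+s\varphi_c+O(s^2)$ in $\mathcal Y$.

From $\nabla W=\nabla\Gamma*W^p$ we get $|\nabla W|\le C\jy^{-2}$. Testing the equation with $W$ and with $y\cdot\nabla_yW$ gives
\[
\int_\cC|\nabla W|^2=J,\qquad \frac12\int_\cC|\nabla_yW|^2+\frac32\int_\cC(\pa_tW)^2=\frac{3J}{p+1}.
\]
This is i). It implies $p(s)=5-cs^2+O(s^4)$ with $c>0$. So small values $s>0$ give all $p$ in an interval $(p_0,5)$, and $p'(s)\ne0$ for them. Below we identify the spaces $H$ for different $s$ through multiplication by $V^{1/2}$. By (a), $\hat T$ and $\hat T'$ are then continuous in $(s,\xi)$ for $\xi\in[0,\pi]$.

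\emph{Step 2: functions odd in $y_1$.} On this subspace and for $s=0$, the largest eigenvalue of $\hat K(0)V$ is simple and equal to $1$. For small $s$ there is still only one eigenvalue above a fixed number less than $1$. It equals $1$, since $\pa_{y_1}W$ is an eigenfunction. On $\{y_1>0\}$ the operator $\hat K(\xi)$ has a kernel $\sum_je^{ij\xi}\Gamma_j$ with all $\Gamma_j>0$, by the method of images. For $0<\xi\le\pi$ its modulus is strictly smaller than $\sum_j\Gamma_j$. Hence $\langle\hat K(\xi)V\phi,\phi\rangle<\|\phi\|_H^2$ for odd $\phi\neq0$, and there is no kernel. The same holds for every reflection of $\R^3$, so only radial functions remain to be studied.

\emph{Step 3: radial functions, $\xi=0$.} Among functions odd in $t$ the kernel has dimension one for $s=0$. For small $s>0$ it is therefore spanned by $\pa_tW$. A kernel element even in $t$ corresponds to a tangent vector to the curve $\{h_1=h_2=0\}$ with zero $p$ component. It vanishes because $p'(s)\ne0$. This proves ii).

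\emph{Step 4: radial functions, $\xi>0$.} By continuity we need only consider small $\xi$. We use $T_\xi=1-G_\xi V$, which is unitarily equivalent to $\hat T(\xi)$. The equivalence does not change $\langle\hat T'Z,Z\rangle$ for $Z$ in the kernel. The function $Y=s^{-1}\pa_tW$ is continuous in $s$ with values in $L^2(\cC)$, and $Y=-2\pi\varphi\sin2\pi t$ for $s=0$. Since $VY$ has zero mean in $t$, the function $T_\xi Y$ is analytic in $\xi$. It vanishes at $\xi=0$, and $\langle T_\xi Y,Y\rangle$ is even in $\xi$. Thus
\[
T_\xi Y=\xi Y_\xi,\qquad\langle T_\xi Y,Y\rangle=\xi^2c_\xi,\qquad Y_0=-2iG_0\pa_tY,
\]
with $Y_\xi,c_\xi$ analytic. Let $E_\xi$ multiply $Y$ by $1/\xi$ and be the identity on $Y^\perp$. Then $\tilde T_\xi=E_\xi T_\xi E_\xi$ extends to $\xi=0$, and both $\tilde T_\xi$ and $\pa_\xi\tilde T_\xi$ are continuous in $(s,\xi)$ for $\xi\ge0$.

Let $s=\xi=0$. A null vector $cY+\psi$ of $\tilde T_0$, with $\psi\perp Y$, satisfies
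\[
cY_0+T_0\psi\in\C Y,\qquad c\,c_0+\langle\psi,Y_0\rangle=0 .
\]
Now $\langle Y_0,\varphi_c\rangle=-2i\int_\cC\varphi_c\,\pa_tY\ne0$, while $\langle Y_0,\dot U\rangle=0$. Pairing the first relation with $\varphi_c$ gives $c=0$, and then $T_0\psi=0$. The second relation gives $\psi\in\C\dot U$. So the kernel is one-dimensional, and by (a)
\[
\langle\pa_\xi\tilde T_0\dot U,\dot U\rangle=\frac1{4\pi}\Big(\int5U^4\dot U\Big)^2=\frac1{16\pi}\Big(\int U^5\Big)^2>0 .
\]
For small $(s,\xi)$ the operator $\tilde T_\xi$ thus has exactly one eigenvalue near zero. It is simple and has positive $\xi$-derivative. This proves iii).
\end{proof}

We increase $p_0$ so that $\frac12<\alpha<0.501$, and we fix $p$ and $W$ for the rest of the paper. If the exceptional value $\xi_*$ does not exist, all terms below which involve $Z$, $\cN$, $z$ or $g$ are to be omitted.

For $\frac12<\nu<1$, and for a symbol whose values are operators between Hilbert spaces, put
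\[
|\hat{\mathcal A}|_\nu=\sup_\xi\|\hat{\mathcal A}(\xi)\|+\Big(\iint\frac{\|\hat{\mathcal A}(\xi)-\hat{\mathcal A}(\xi')\|^2}{|e^{i\xi}-e^{i\xi'}|^{1+2\nu}}\,d\xi\,d\xi'\Big)^{1/2}.
\]
This is finite for Lipschitz symbols.

\begin{lem}\label{L:mult}
We have $\sup_n\|(\mathcal Af)_n\|\le C_\nu|\hat{\mathcal A}|_\nu\sup_n\|f_n\|$, in the norms of these Hilbert spaces, the series defining $\mathcal Af$ being weakly convergent.
\end{lem}

\begin{proof}
For a unit vector $h$, Parseval's identity for $\hat{\mathcal A}(\xi)^*h$ gives $\sum_j\jb j^{2\nu}\|\mathcal A_j^*h\|^2\le C|\hat{\mathcal A}|^2_\nu$. Hence $\sum_j\|\mathcal A_j^*h\|\le C|\hat{\mathcal A}|_\nu$.
\end{proof}

\section{Further preliminary results}\label{S:3}

In this section and the next, $\ell>0$ is a small parameter and
\[
R=\ell^{-\alpha},\qquad A=\kappa\,\ell^{-(2+\alpha)/3},
\]
where $\kappa>0$ is fixed. Note that $\ell^{-5/6}\le CA$, $A\le C\ell^{-0.834}$ and $R^{2-p}=\ell^{2-\alpha}$. We write $a\lesssim b$ if $a\le C_\eta\ell^{-\eta}b$ for every $\eta>0$. Slow variation in $t$ is measured by the algebra norm
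\[
\|f\|_*=\|f\|+\ell^{-1}\|\delta f\|\le3\ell^{-1}\|f\| .
\]
We write $f=O(b)$ if $\|f\|\lesssim b$, and $f=O_*(b)$ if $\|f\|_*\lesssim b$.

To bend and stretch $W$ we identify $X$ with the quaternion $t+y\in\HH$. Given $k\in L^\infty(\R;\HH)$ and $q(0)\ne0$, define
\begin{equation}\label{Phi}
q'=qk,\qquad\gamma(t)=\int_0^tq,\qquad\lambda=\ell|q|,\qquad\Phi(X)=\ell\big(\gamma(t)+q(t)y\big).
\end{equation}
The Jacobian of $\Phi$ is $\lambda^4(1+\re(ky))$. Let $\Gamma_r(X)=\chi(|X|/r)\Gamma(X)$. For $X'=(t',y')$ put $Q(s)=q(t')^{-1}q(s)$, which depends only on $k$, and
\[
\Xi(X,X')=(\ell q(t'))^{-1}\big(\Phi(X)-\Phi(X')\big)=\int_{t'}^tQ(s)\,ds+Q(t)y-y' .
\]
In the coordinates $\Phi$, the truncated Newton potential will be the operator
\begin{equation}\label{Kk}
K_k\rho(X)=\int_{|y'|\le R,\ |t-t'|\le2A}|Q(t)|^\alpha\big(1+\re(k(t')y')\big)\,\Gamma_A(\Xi)\,\rho(X')\,dX' .
\end{equation}
Note that $\tau K_k=K_{\tau k}\tau$ and $K_0\rho=\Gamma_A*(\one_{|y|\le R}\rho)$. The derivative of $K_kW^p$ at $k=0$ is
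\[
\cM k(X)=\int_{|y'|\le R}\mathfrak m_k(X,X')W^p(X')\,dX',
\]
where
\begin{multline*}
\mathfrak m_k=\re\Big(\alpha\int_{t'}^tk+k(t')y'\Big)\Gamma_A(X-X')\\
+\nabla\Gamma_A(X-X')\cdot\int_{t'}^tk(s)(t-s+y)\,ds .
\end{multline*}
This formula defines $\cM k$ on all of $\R^4$. Restricted to step functions $k$ and complexified, $\cM$ has coefficients $\cM_j:\C^4\to H$. Let $\mathsf P$ be the orthogonal projection of $H$ onto $\ker\hat T(0)$.

\begin{lem}\label{L:M}
With constants independent of $\ell$, the following hold.
\begin{itemize}
\item[i)] Let $|\rho|\le\jy^{1-p}$. On the ball $\|k\|\le(100A)^{-1}$, the first two differentials of $k\mapsto K_k\rho\in L^\infty(\{|y|\le R\})$ are bounded by $C\log A$ and $CA\log A$ respectively. Also $\|\cM k\|\le C\|k\|\log A$.
\item[ii)] $\|\cM_j\|\le C\jb j^{-1}$ and $\|\cM_{j+1}-\cM_j\|+\|\mathsf P\cM_j\|\le C\jb j^{-2}$. Moreover $\cM_j=0$ for $|j|>2A$.
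\item[iii)] As $\ell\to0$, $\mathsf P\hat\cM(0)$ converges to an isomorphism of $\C^4$ onto $\ker\hat T(0)$.
\end{itemize}
\end{lem}

\begin{proof}
i) For $j=1,2$, the $j$-th differential of $Q(s)$ in $k$ is bounded by $C|s-t'|^j$. That of $\Xi$ is therefore bounded by
\[
C|t-t'|^j(|t-t'|+|y|)\le C|X-X'|\,(|X-X'|+|y'|)^j .
\]
Also $|\Xi-(X-X')|\le\frac12|X-X'|$. So the $j$-th differential of the kernel in \eqref{Kk} is bounded by $C|X-X'|^{-2}(|X-X'|+|y'|)^j$ and vanishes for $|X-X'|>2A$. The same bound with $j=1$ holds for $\mathfrak m_k/\|k\|$ at every $X$. Integration against $\jb{y'}^{1-p}$, using \eqref{pot}, gives i).

ii) Let $k$ be supported in $[-\frac12,\frac12]$, with $|k|\le1$. Then $|\mathfrak m_k|\le C\jb{y'}|X-X'|^{-2}$. For $|t|\ge1$ we also have $|\nabla_X\mathfrak m_k|\le C\jb{y'}|X-X'|^{-3}$, and $\mathfrak m_k=0$ unless $|t|-\frac12\le|t-t'|\le A$. Hence $|\cM k|\le C\jb t^{-1}$, and $|\nabla\cM k|\le Ct^{-2}$ for $|t|\ge1$. This gives all the assertions. For the one on $\mathsf P\cM_j$, note that $V\nabla W=\nabla(W^p)$ has zero integral over $\cC$ and is bounded by $C\jy^{-p-1}$.

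iii) Put $\rho=W^p$. We must find the limit of $\int_\cC\nabla\rho\,\cM k$ for constant $k$. If we integrate in $X$ first, the cancellation just used bounds the remaining integrand by $C\jb{y'}^{1-p}\jb{t'}^{-2}$. By dominated convergence we may therefore replace $\Gamma_A$ by $\Gamma$ and $R$ by $\infty$, taking the integral in $t-t'$ as a principal value at infinity. Put $\vartheta=t-t'$ and evaluate $\Gamma$ at $X-X'$. For $k=1$, and for an imaginary unit $k=e$, a direct calculation gives
\begin{align*}
\mathfrak m_1&=(\alpha-1)\vartheta\,\Gamma+\tfrac12(|y|^2-|y'|^2)\,\pa_t\Gamma,\\
\mathfrak m_e&=-(e\cdot y')\,\Gamma-\tfrac12\,e\cdot(y+y')\,\vartheta\,\pa_t\Gamma-y'\cdot(e\times y)\,\pa_t\Gamma .
\end{align*}
The last term integrates to zero against the radial function $\rho(X')$. By rotational symmetry the limit matrix is diagonal.

On the Fourier side one finds $(t\Gamma)*\rho=-2K\pa_tW$. The second term of $\mathfrak m_1$ contributes $\frac12(|y|^2K\pa_t\rho-K(|y|^2\pa_t\rho))$, which is orthogonal to $\pa_t\rho$ in $L^2(\cC)$. So the entry for $k=1$ is
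\[
2(1-\alpha)\int_\cC(\pa_tW)^2\ne0 .
\]
Let $\mathcal Q$ be the convolution with the even kernel $t\pa_t\Gamma$. Plancherel's theorem gives $\int_\cC\rho\,\mathcal Q\rho=-J+2\int_\cC(\pa_tW)^2$. By Proposition \ref{P:W} i), the entry for $k=e$ is
\begin{multline*}
-\int_\cC(e\cdot y)W^p\pa_eW-\frac12\int_\cC(e\cdot y)\,\pa_e(\rho\,\mathcal Q\rho)\\
=\frac J{p+1}+\frac12\int_\cC\rho\,\mathcal Q\rho=\frac{3-p}{p+1}J\ne0 .\qedhere
\end{multline*}
\end{proof}

Fix a smooth cut-off $\chi_*$ on the circle, equal to $1$ near $\xi_*$ and to $0$ near $0$. Let $\cN$ be the operator, from complex sequences to functions, with symbol
\[
\hat\cN(\xi)=\frac{\chi_*(\xi)\,\hat T(\xi)Z}{e^{i\xi}-e^{i\xi_*}} .
\]
By (c), its coefficients decay rapidly in the supremum norm. Note that $ie^{i\xi_*}\hat\cN(\xi_*)=\hat T'(\xi_*)Z$.

We now compensate for the kernel of $T$ in two different ways.

\begin{lem}[Inversion by modulation]\label{L:I}
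For every bounded real $f$ there are a real function $\phi$, a sequence $k$ in $\HH$ and a sequence $g$ in $\C$, depending linearly on $f$, such that
\[
T\phi-\cM k+\re\cN g=f,\qquad\|\phi\|_*+\|k\|_*+\ell^{-1}\|g\|\lesssim\|f\|_* .
\]
\end{lem}

\begin{proof}
By Lemma \ref{L:M} ii), summation by parts and Parseval's identity,
\[
\|\hat\cM(\xi)\|\le C\min\{\log A,\ \log(2\pi/|\xi|)\},\qquad|\hat\cM|_\nu\le C_\nu A^{\nu-1/2}.
\]
Moreover $\mathsf P\hat\cM$ is equicontinuous in $\xi$. Consider $(\phi,k)\mapsto\hat T(\xi)\phi-\hat\cM(\xi)k$ on $\ker\mathsf P\times\C^4$, and split the target by $1-\mathsf P$ and $\mathsf P$. For small $\xi$ the diagonal blocks have uniformly bounded inverses, by Lemma \ref{L:M} iii). The product of the norms of the other two blocks is at most $C|\xi|\log(2\pi/|\xi|)$. So on an interval $|\xi|\le\xi_0$, independent of $\ell$, this map has an inverse $\mathcal R_0(\xi)$ of norm at most $C\log A$.

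Choose a smooth partition of unity $1=\chi_0(\xi)+\chi_1(\xi)+\chi_1(-\xi)$, with $\chi_0$ even and supported in $(-\xi_0,\xi_0)$, and with $\chi_1=0$ near $0$ and near $-\xi_*$. The resolvent identity gives $|\chi_0\mathcal R_0|_\nu\le C_\nu A^{\nu-1/2}\log^2A$. On the support of $\chi_1$ the map $\mathcal A(\xi):(\phi,g)\mapsto\hat T(\xi)\phi+\hat\cN(\xi)g$ is onto, by Proposition \ref{P:W} iii). It has there the Lipschitz right inverse $\mathcal R_1=\mathcal A^*(\mathcal A\mathcal A^*)^{-1}$.

Apply to $f$ the operators with symbols $\chi_0\mathcal R_0$ and $2\chi_1\mathcal R_1$, add the results, and take the real part of the equation so obtained. This produces a solution. Lemma \ref{L:mult}, with $\nu$ close to $\frac12$, and \eqref{boot} give $\|\phi\|+\|k\|\lesssim\|f\|$. All the operators commute with $\delta$, so the same holds for $\|\cdot\|_*$. Finally, the symbol of $f\mapsto g$ vanishes near $0$ and is thus divisible by $e^{i\xi}-1$. Hence $\|g\|\le C\|\delta f\|$.
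\end{proof}

In the space of the variable $y$ put
\[
e_0=(1,0,0),\qquad e_\pm=(1,\pm1,0)/\sqrt2 .
\]
For $i\in\{0,+,-\}$, let $\pi_i$ be the orthogonal projection onto $e_i^\perp$.

\begin{lem}[Inversion by transversal sources]\label{L:II}
There is $C_0$ with the following property. For every bounded real $f$ there are real functions $\phi$ and $\Pi_\pm=\Pi_\pm(t,\pi_\pm y)$, with $\Pi_\pm=0$ for $|\pi_\pm y|\ge C_0$, such that
\[
T\phi-KV(\Pi_++\Pi_-)=f,\qquad\|\phi\|+\|\Pi_\pm\|_{C^2}\le C_0\|f\| .
\]
If $f$ is even in $y_1$, the same holds with a single function $\Pi_0(t,\pi_0y)$ in place of $\Pi_++\Pi_-$. The solution operators are linear and commute with $\tau$.
\end{lem}

\begin{proof}
An element $\psi$ of the kernel of some $\hat T(\xi)$ is the sum of a radial function and of $c\cdot\nabla_yW$, with $c\in\C^3$. Suppose that $V\psi$ has zero integral along all lines parallel to $e_i$. Then its Fourier transform in $y$ vanishes on the plane $e_i^\perp$. The even part of this identity shows that the radial summand is zero. The odd part, near the origin, shows that $c\in\C e_i$. Hence $\psi=0$ if this happens for both $e_+$ and $e_-$, or if it happens for $e_0$ and $\psi$ is even in $y_1$.

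The kernels are finite-dimensional and occur only at $0$ and $\pm\xi_*$. So there are finitely many real functions $\Pi^l$, each of them a test function of $(t,\pi_+y)$ or of $(t,\pi_-y)$ supported in $|t|<\frac12$, such that no nonzero kernel element is orthogonal in $H$ to all of them. The map
\[
\mathcal A(\xi):(\phi,(c_l))\mapsto\hat T(\xi)\phi-\hat K(\xi)V\sum_lc_l\Pi^l
\]
has closed range. A vector orthogonal to the range lies in $\ker\hat T(\xi)$, and is then orthogonal to all the $\Pi^l$. So $\mathcal A(\xi)$ is onto for every $\xi$. We apply Lemma \ref{L:mult} to $\mathcal A^*(\mathcal A\mathcal A^*)^{-1}$ and use \eqref{boot}. For the second assertion we argue in the same way on the subspace of functions even in $y_1$.
\end{proof}

\section{A single filament}\label{S:4}

We now place a filament in a given background $F$. Put $\beta=\frac9{10}$. Let $\eps=\ell$ or $\eps=\ell^{1.3}$, and assume, for a fixed $M$, that
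\begin{equation}\label{hyp1}
\|F\|_{C^{1,\beta}(\R^4)}\le M,\qquad M^{-1}\le|q|\le M,\qquad k=O_*(\eps).
\end{equation}
The constants below may depend on $M$ and $\kappa$. Error terms are measured on $\{|y|\le R\}$.

Let $\cF=\lambda^\alpha F\circ\Phi$, and let $\cF^\flat$ be the step function with values $\cF(n,0)$. We have $\|D\Phi\|\le C\ell$ and $\delta D\Phi=O(\ell^2)$. So the chain rule gives $\nabla\cF=O(\ell^{1+\alpha})$ and $\delta\nabla\cF=O(\ell^{1+\alpha+\beta})$. Put
\[
\bar b=\big((\Gamma-\Gamma_A)*(\one_{|y|\le R}W^p)\big)(0)\le C/A,\qquad b=\cF^\flat-\bar b,\qquad r=\cF-\cF^\flat .
\]
Then
\begin{equation}\label{b}
\begin{gathered}
\|b\|\le C\ell^\alpha,\qquad\delta b=O(\ell^{1+\alpha}),\\
\delta b=O_*(\ell^{1.4}),\qquad r/\jy=O_*(\ell^{1.4}).
\end{gathered}
\end{equation}

The kernel of $\hat T(0)$ consists of odd functions of $X$. By \eqref{boot}, $T$ is therefore invertible on bounded, even, periodic functions. With $V_1=p(p-1)W^{p-2}$, we define $W_1,W_2$ in this class by
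\[
TW_1=1,\qquad TW_2=\tfrac12K(V_1W_1^2).
\]
The background shifts the resonant frequency $\xi_*$. To account for this, let
\[
c_*=\frac{\int_\cC V_1W_1|Z|^2}{\langle\hat T'(\xi_*)Z,Z\rangle}.
\]
It is essential that $c_*$ is real. By the Fredholm alternative and \eqref{boot}, there is a bounded continuous $Z_1$ on $\overline\cC$ with
\begin{equation}\label{Z1}
\hat T(\xi_*)Z_1+c_*\hat T'(\xi_*)Z=\hat K(\xi_*)(V_1W_1Z).
\end{equation}
For a complex sequence $z$, let $\tilde z$ be its image under the operator with symbol $\chi_*$, and let $\tilde zZ$ be the function with pieces $\tilde z_nZ$. Put
\begin{equation}\label{g}
w_o=\re\big(\tilde zZ+\widetilde{bz}\,Z_1\big),\qquad g_n=z_{n+1}-e^{i(\xi_*+c_*b_n)}z_n .
\end{equation}
Our ansatz is
\begin{equation}\label{ansatz}
w=W+h+w_o,\qquad h=bW_1+b^2W_2+\phi+\Pi+r .
\end{equation}

\begin{lem}\label{L:res}
Assume \eqref{hyp1}, and let $\phi,\Pi=O_*(\eps)$ on $\R^4$. If $\eps=\ell$, let $z=0$. If $\eps=\ell^{1.3}$, let $z=O(\eps)$ and $g=O(\ell\eps)$. Then, on $\{|y|\le R\}$, we have $|w-W|\le C\ell^\alpha$, and the residual
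\[
\mathcal R:=w-K_kw_+^p-\cF-\Pi
\]
satisfies
\[
\mathcal R=T\phi-KV\Pi-\cM k+\re\cN g+O_*\big(\ell^{2\alpha+0.3}+A\eps^2\big).
\]
\end{lem}

\begin{proof}
Note that $1.3<2\alpha+0.3<\frac43$. So errors $O_*(\ell^{4/3})$ are admissible. For terms containing $z$, errors $O(\ell^{2\alpha}\eps)$ are admissible too. We often use that $\ell^\alpha\jy\le2$ for $|y|\le R$. In particular
\[
|h|\le C\ell^\alpha,\qquad h=O_*(\ell^\alpha),\qquad|w_o|\lesssim\eps\jy^{-1}.
\]

\emph{Step 1: the oscillating term.} We claim that
\begin{equation}\label{osc}
Tw_o-K\big(bV_1W_1\re(\tilde zZ)\big)=\re\cN g+O(\ell^{2\alpha}\eps).
\end{equation}
By \eqref{b} and \eqref{g},
\[
(\tau-e^{i\xi_*})z=g+ic_*e^{i\xi_*}bz+O(\ell^{2\alpha}\eps),\qquad(\tau-e^{i\xi_*})(bz)=O(\ell^{2\alpha}\eps).
\]
Also $b\tilde z-\widetilde{bz}=O(\ell^{1+\alpha}\eps)$, and $T(\tilde zZ)=\cN(\tau-e^{i\xi_*})z$. Up to $O(\ell^{2\alpha}\eps)$, the difference between the two sides of \eqref{osc} is therefore the real part of the image of $bz$ under the operator with symbol
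\[
ic_*e^{i\xi_*}\hat\cN(\xi)+\chi_*(\xi)\big(\hat T(\xi)Z_1-\hat K(\xi)(V_1W_1Z)\big).
\]
This symbol is smooth by (c), and it vanishes at $\xi_*$ by \eqref{Z1}. So it is divisible by $e^{i\xi}-e^{i\xi_*}$, which proves \eqref{osc}.

\emph{Step 2: from $K_k$ to $K_0$.} Split $w_+^p$ into the three terms
\[
W^p,\qquad(W+h)_+^p-W^p=\jy^{1-p}O_*(\ell^\alpha),\qquad w_+^p-(W+h)_+^p=\jy^{1-p}O(\|z\|).
\]
Use Lemma \ref{L:M} i) together with $\tau K_k=K_{\tau k}\tau$. Applied to these terms, $K_k-K_0$ gives respectively $\cM k+O_*(A\eps^2)$, $O_*(\ell^\alpha\eps)$ and $O(\eps\|z\|)$. Thus $K_kw_+^p=K_0w_+^p+\cM k$ up to admissible errors.

\emph{Step 3: Taylor expansion.} Write $w_+^p=W^p+\rho_1+\rho_2+\rho_3+\rho_4$, where
\begin{gather*}
\rho_1=V(bW_1+b^2W_2+\phi+\Pi)+\tfrac12b^2V_1W_1^2,\\
\rho_2=Vw_o+bV_1W_1\re(\tilde zZ),\qquad\rho_3=(W+h)_+^p-W^p-\rho_1 .
\end{gather*}
The function $h_1=h-bW_1$ satisfies $|h_1|+\ell^{-1}|\delta h_1|\lesssim\ell^{2\alpha}+\eps+\ell^{1.4}\jy$. Now $\rho_3$ is the sum of $Vr$, of $\frac12V_1h_1(h+bW_1)$, and of the cubic Taylor remainder. Hence
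\[
|\rho_3|+\ell^{-1}|\delta\rho_3|\lesssim\ell^{1.4}\jy^{2-p}+\ell^{3\alpha}\jy^{3-p}.
\]
By \eqref{pot} and $\ell^{3\alpha}R^{5-p}=\ell^{2-\alpha}$, we get $K_0\rho_3=O_*(\ell^{1.4})$. If $z=0$, then $\rho_4=0$. Otherwise $\eps\le\ell^{2\alpha}$ and
\[
|p(W+h)_+^{p-1}-V-bV_1W_1|\lesssim\ell^{2\alpha}\jy^{3-p}.
\]
With the decay of $w_o$, this gives $|\rho_4|\lesssim\ell^{2\alpha}\eps\jy^{2-p}$. So $K_0\rho_4=O(\ell^{2\alpha}\eps)$.

\emph{Step 4: from $K_0$ to $K$.} We have
\[
(K-K_0)\rho=K(\one_{|y|>R}\rho)+(\Gamma-\Gamma_A)*(\one_{|y|\le R}\rho),
\]
and $|\nabla^j(\Gamma-\Gamma_A)|\le C(A+|t|)^{-2-j}$.

For $\rho=W^p$ both terms are periodic, and the first is at most $C\ell^{2-\alpha}$. The second is even in $X$ and its Hessian is bounded by $CA^{-3}$. So it differs from $\bar b$ by at most $CR^2A^{-3}\le C\ell^{2-\alpha}$.

For $\rho=\rho_1$ the first term is $O_*(\ell^\alpha R^{3-p}+\ell^{2\alpha}R^{4-p})=O_*(\ell^{2-\alpha})$. The second is $O_*(\ell^\alpha/A)=O_*(\ell^{4/3})$.

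Finally, $\rho_2=V\re(\tilde zZ)+\jy^{1-p}O(\ell^\alpha\eps)$ on $\R^4$. The first summand is $\jy^{-p}O(\eps)$. Since $\chi_*$ vanishes near $0$, it is also the image under $\delta$ of a function with the same bound. Hence
\[
(K-K_0)\rho_2=O\big(\eps(\ell^{2-\alpha}+A^{-2}+\ell^\alpha/A)\big)=O(\ell^{4/3}\eps).
\]
Altogether, $K_0w_+^p=W-\bar b+K\rho_1+K\rho_2$ up to admissible errors.

\emph{Step 5: conclusion.} If $|\rho|\le\jy^{2-p}$, the part of $\rho$ in one cell has potential at most $C\jb j^{3-p}$ at a distance of $j$ cells. So, for periodic $\rho$ and any sequence $c$,
\[
\|K(c\rho)-cK\rho\|\le C\sum_j\jb j^{3-p}\min\{|j|\,\|\delta c\|,\|c\|\}\le C\ell^{p-5}(\|\delta c\|+\ell\|c\|).
\]
We apply this to $c=b,\ \delta b,\ b^2,\ \delta(b^2)$ and recall that $p>4.99$. With \eqref{b} and the equations for $W_1,W_2$, we obtain
\[
K\rho_1=b(W_1-1)+b^2W_2+KV(\phi+\Pi)+O_*(\ell^{1.39}).
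\]
By \eqref{osc}, $K\rho_2=w_o-\re\cN g+O(\ell^{2\alpha}\eps)$. On the other hand
\begin{equation}\label{wF}
w-\cF-\Pi=W-\bar b+b(W_1-1)+b^2W_2+\phi+w_o .
\end{equation}
Subtraction gives the result.
\end{proof}

We pass to the physical variables $x=(x_1,x')\in\R\times\R^3$. Put $m=\int_\cC W^p$ and $a=20\ell A$, so that $a^3$ is a fixed multiple of $\ell^{1-\alpha}$.

\begin{prop}\label{P:fil}
Fix $M>0$ and a smooth function $\theta:\R\to(0,1]$ which is constant outside a compact interval. For small $\ell$ there is a closed ball $\mathcal E$ in a Banach space with the following property. To each $f\in\mathcal E$ and each $F$ with $\|F\|_{C^{1,\beta}(\R^4)}\le M$ there correspond an element $\mathcal T(f,F)\in\mathcal E$, a set $D$, and bounded functions $S,\rho,\sigma,P_0,P_+,P_-$. Uniformly in $(f,F)$, they satisfy iv) in $\R^4$, and i), ii), iii), v) in $\{|x_1|\le M\}$.
\begin{itemize}
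\item[i)] $-\Delta S=\rho-\sigma$, $D\subset\{|x'|\le\ell^{0.29}\}$, and $S=\sigma=0$ for $|x'|\ge a/10$.
\item[ii)] $|\sigma|\le C$. For $\zeta\in C_c(-M,M)$ we have $\ell^{\alpha-1}\int\zeta(x_1)\sigma\,dx\to m\int\zeta\theta\,dx_1$ as $\ell\to0$.
\item[iii)] $0\le S\le Ca^3/(\ell+|x'-\omega(x_1)|)$ for some $1$-Lipschitz function $\omega$, and $S\le C$ outside $D$.
\item[iv)] $P_i$ has finite $C^2$ norm and is constant in the direction $e_i$. We have $P_0=0$ for $|\pi_0x'|\ge\ell^{0.2}$, $P_\pm=0$ for $|\pi_\pm x'|\ge\ell^{0.3}$, and $\|P_i\|+\|(\Delta P_i)_+\|\to0$ as $\ell\to0$. The function $P_0$ does not depend on $(f,F)$. If $\theta\equiv1$, all the $P_i$ vanish.
\item[v)] If $\mathcal T(f,F)=f$, then $\rho=\one_D\,(S+F+P_0+P_++P_-)_+^p$.
\end{itemize}
For fixed $\ell$, the map $\mathcal T$ is continuous with relatively compact range, and $\one_D$, $S$, $\sigma$, $P_i$, $\Delta P_i$ depend continuously on $(f,F)$ in $L^1_{loc}$.
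\end{prop}

\begin{proof}
Let $n_0=C/\ell$, with $C$ large in terms of $M$ and $\min\theta$. The Banach space consists of the families $(f_n)_{|n|\le2n_0}$ of real continuous functions on $\overline\cC\cap\{|y|\le R\}$. We extend them by zero and use the norm $\|\cdot\|_*$. We first define the ingredients of \eqref{ansatz}.

\emph{Case 1: $\theta\equiv1$.} Let $\eps=\ell^{1.3}$ and $\mathcal E=\{\|f\|_*\le\eps\}$. Let $(\phi,k^0,g^0)$ be given by Lemma \ref{L:I}. Put
\[
\zeta_n=\chi(|n|/8n_0),\qquad k=\zeta k^0,\qquad q(0)=1,\qquad\Pi=0,\qquad P_i=0.
\]
Then $q-1=O(\ell^{0.3})$, and $\ell|\gamma(t)-t|\lesssim\ell^{0.3}$ for $|t|\le n_0$. Now $b$ is defined. Solve
\[
z^0_{n+1}=e^{i(\xi_*+c_*b_n)}z_n^0+g_n^0\quad(n\in\mathbb Z),\qquad z^0_0=0,
\]
and put $z=\zeta z^0$. As $c_*$ is real, $|z^0_n|\le|n|\,\|g^0\|$. So $z=O(\eps)$, and the sequence $g$ of \eqref{g} is $O(\ell\eps)$. For $|n|<4n_0-1$ we have $k=k^0$ and $g=g^0$. The operator $\cM$ has range at most $2A\ll n_0$, and the coefficients of $\cN$ decay rapidly. So Lemma \ref{L:res} gives
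\[
\mathcal R=f+O_*(\ell^{2\alpha+0.3})\qquad\text{for }|t|\le3n_0 .
\]

\emph{Case 2: $\theta\not\equiv1$.} Let $\eps=\ell$, $z=0$ and $\mathcal E=\{\|f\|_*\le\ell^{1.15}\}$. Define a real curve by $\gamma'=\theta(\ell\gamma)^{1/(1-\alpha)}$ and $\gamma(0)=0$, and put $q=\gamma'$ and $k=q'/q$. Then $|k|\le C\ell$ and $|k'|\le C\ell^2$, and $\Phi(t,y)=\ell(\gamma(t),q(t)y)$ is a diffeomorphism of $\R^4$. Since $\cM k$ is radial, Lemma \ref{L:II} provides solutions of
\[
T\phi^0-KV\Pi_0=\cM k,\qquad T\phi^1-KV(\Pi_++\Pi_-)=f .
\]
We have $\|\Pi_i\|_{C^2}\le C\eps_i$, where $\eps_0=\ell\log(1/\ell)$ and $\eps_\pm=\ell^{1.15}$. To make the $\Pi_i$ almost superharmonic, put
\[
A_0=\ell^{-0.8},\qquad A_\pm=\ell^{-0.7},\qquad\Lambda_i=C_1\eps_i\,\chi\Big(\frac{|\pi_iy|}{A_i}\Big)\log\frac{A_i}{\jb{\pi_iy}},
\]
with a large constant $C_1$. These functions are even and independent of $t$, so we can solve $T\phi^2=KV\sum_i\Lambda_i$ in the even periodic class. Put
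\[
\phi=\phi^0+\phi^1+\phi^2,\qquad\Pi=\sum_i(\Pi_i+\Lambda_i),\qquad P_i=\big(\lambda^{-\alpha}(\Pi_i+\Lambda_i)\big)\circ\Phi^{-1}.
\]
Then $\phi,\Pi=O_*(\ell)$ and $T\phi-KV\Pi-\cM k=f$. Lemma \ref{L:res} gives
\[
\mathcal R=f+O_*(\ell^{1.166}).
\]

In iv), only the bound for $(\Delta P_i)_+$ needs an argument. With $\mathsf D=\pa_t-k\,y\cdot\nabla_y$,
\[
\lambda^{\alpha+2}(\Delta P_i)\circ\Phi=\big(\Delta_y+(\mathsf D-(\alpha+1)k)(\mathsf D-\alpha k)\big)(\Pi_i+\Lambda_i).
\]
The contribution of $\Pi_i$ is at most $C\eps_i$, with $C$ independent of $C_1$, and it is supported in $|\pi_iy|\le C_0$. That of $\Lambda_i$ is at most
\[
C_1\eps_i\Big(-2\chi(|\pi_iy|/A_i)\jb{\pi_iy}^{-4}+CA_i^{-2}+C\ell^2\log(1/\ell)\Big).
\]
For $C_1$ large we obtain $\Delta P_i\le C\ell^{-2-\alpha}\eps_iA_i^{-2}\le C\ell^{0.04}$.

\emph{Conclusion in both cases.} Put
\[
\mathcal T(f,F)_n=\chi(|n|/2n_0)\,(f-\mathcal R)_n .
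\]
Since $2\alpha+0.3>1.3$ and $1.166>1.15$, this belongs to $\mathcal E$ for small $\ell$. At a fixed point, $\mathcal R=0$ on the cells with $|n|\le n_0$.

On $\{|y|\le R\}$ the map $\ell^{-1}\Phi$ is bi-Lipschitz, uniformly in $\ell$; in Case 1 its differential is uniformly close to the identity. Let $D=\Phi(\{|y|\le R\})$. Put $\rho=(\lambda^{-\alpha}w_+)^p\circ\Phi^{-1}$ on $D$ and $\rho=0$ elsewhere, and
\[
S(x)=\int_D\Gamma_{A\lambda(t')}(x-\tilde x)\,\rho(\tilde x)\,d\tilde x,\qquad\tilde x=\Phi(X').
\]
In both cases $|\Xi|>A$ when $|t-t'|>2A$. Since $\alpha p=\alpha+2$, a change of variables gives
\begin{equation}\label{SK}
\lambda^\alpha S\circ\Phi=K_kw_+^p\qquad\text{on }\{|y|\le R\}.
\end{equation}
Thus $\mathcal R=0$ means that $\lambda^{-\alpha}w=(S+F+\sum_iP_i)\circ\Phi$, which is v).

We have $-\Delta\Gamma_r=\delta_0-r^{-4}\varrho(\cdot/r)$, where $\delta_0$ is the Dirac mass and $\varrho$ is smooth, supported in $\overline B_1$, and has integral $1$. This defines $\sigma$ as a mollification of $\rho$ at a scale comparable to $a$, and i) follows. Since $|w-W|\le C\ell^\alpha$, the image of one cell carries the mass $(m+o(1))\lambda^{2-\alpha}$ of $\rho$. It corresponds to an $x_1$-interval of length $(1+o(1))\lambda$ on the curve $\ell\gamma$, and $\lambda^{1-\alpha}=(\theta+o(1))\ell^{1-\alpha}$. This gives the limit in ii), and also $|\sigma|\le Ca^{-4}\cdot a\ell^{1-\alpha}\le C$.

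The curve $\ell\gamma$ is the graph of a $1$-Lipschitz function $\omega$. With $\varsigma=|x'-\omega(x_1)|/\ell$ we have $\rho\le C\ell^{-\alpha-2}\jb\varsigma^{-p}$, and $\varsigma\ge R/C$ outside $D$. Straightening the graph and using \eqref{pot}, we get $S\le\Gamma*\rho\le C\ell^{-\alpha}\jb\varsigma^{-1}$. This is iii).

The continuity statements are clear from the formulas. For compactness, fix $\ell$ and use \eqref{wF}. On each cell, $f-\mathcal R$ is the sum of $f-\phi$, of the function \eqref{SK}, and of a bounded combination of finitely many fixed continuous functions. The function \eqref{SK} is uniformly Lipschitz. By the linear equations defining $\phi$, the difference $f-\phi$ is the sum of the uniformly Lipschitz function $-KV(\phi+\Pi)$ and of another such combination. The Arzel\`a--Ascoli theorem applies.
\end{proof}

\section{Removing the defect from a bounded region}\label{S:5}

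Let $d(x)=1$, $x_4$ or $\sin x_4$, according as $\Omega$ is the whole space, the half-space or the slab. Fix $s\ge0$ and put $\Omega'=\Omega\setminus\overline B_s$. For $r>\max\{4,s\}$ let $\Omega_r=\Omega\cap(-r,r)^4$, and let
\[
\cX_r=\{v\in C^{1,\beta}(\overline\Omega_r):\ \Delta v\in L^\infty(\Omega_r),\ v=0\text{ on }\pa\Omega\cap\overline\Omega_r\}.
\]
We measure approximation by
\[
[w]_r=\|w\|_{L^\infty(\Omega\cap B_s)}+\sup_{x\in\R^4}\int_{\Omega_r}\frac{|w(\tilde x)|}{d(\tilde x)\,|x-\tilde x|^3}\,d\tilde x .
\]
On $\cX_r$ this norm is dominated by the $C^1$ norm, and it dominates the $L^1$ norm.

\begin{definition}
A function $\mu\in L^\infty_{loc}(\overline\Omega)$ is \emph{removable} if the following holds. Whenever $r<r'$, $\eta>0$, and $v\in\cX_{r'}$ has defect $\mu$ in $\Omega_{r'}$, there is $u\in\cX_r$ with $\cD(u)=0$ and $[u-v]_r<\eta$.
\end{definition}

The zero function is removable. To show that $\mu$ is removable, it suffices to approximate $v$ on an intermediate box by functions whose defects are restrictions of removable functions.

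We choose this box, and call it $\Omega_r$ again, so that
\[
L=-\Delta-pv_+^{p-1}
\]
is invertible with Dirichlet conditions on $\pa\Omega_r$. This excludes only countably many $r$, because each eigenvalue is strictly decreasing in $r$ by unique continuation. By odd reflection across the faces, $L^{-1}$ maps $L^\infty(\Omega_r)$ into $W^{2,q}(\Omega_r)$ for all finite $q$. It is therefore compact into $C^{1,\beta}(\overline\Omega_r)$, and it turns bounded weak$^*$ convergent sequences into convergent ones. Put
\begin{gather*}
\Psi(\psi,e)=L^{-1}\big((v+\psi)_+^p-v_+^p-pv_+^{p-1}\psi+e\big),\\
\mathcal B_\eta=\{\psi:\ \|\psi\|_{C^{1,\beta}(\overline\Omega_r)}\le\eta,\ \psi=0\text{ on }\pa\Omega_r\}.
\end{gather*}
The nonlinear term is quadratic in $\psi$. So, for every small $\eta>0$ and every $C$,
\begin{equation}\label{outer}
\Psi(\mathcal B_\eta,e)\subset\mathcal B_\eta\quad\text{if }\|e\|\le C\text{ and $e$ is weak$^*$ close enough to }0 .
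\end{equation}
Moreover, $\psi=\Psi(\psi,e)$ means that $\cD(v+\psi)=\cD(v)+e$.

\begin{lem}\label{L:closed}
If $\mu_j$ are removable and $\mu_j\to\mu$ weak$^*$ in every $L^\infty(\Omega_r)$, then $\mu$ is removable.
\end{lem}

\begin{proof}
Apply \eqref{outer} and Schauder's theorem with $e=\mu_j-\mu$.
\end{proof}

A direction is \emph{horizontal} if it is orthogonal to the $x_4$-axis. A \emph{frame} is a system of coordinates $(x_1,x')$ obtained by rotating the first three variables. In a frame, the $x_1$-axis and the directions $e_0,e_\pm$ of the $x'$-space are horizontal. A \emph{prism} is a set $\Sigma=\R\times Q$, where $Q$ is a closed coordinate cube of the $x'$-space.

\begin{lem}[Arrays of filaments]\label{L:array}
Let $\Sigma\subset\Omega'$ be a prism, let $c>0$, and let $\theta$ be as in Proposition \ref{P:fil}. If $\theta\not\equiv1$, assume also that $\Sigma+\R e_i\subset\Omega'$ for $i\in\{0,+,-\}$. Then, with $v$ and $r$ as above, there are functions $u\in\cX_r$ with $[u-v]_r$ arbitrarily small and
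\[
\cD(u)=\cD(v)-c\,\theta(x_1)\one_\Sigma+\nu_0+\nu_++\nu_- .
\]
Here $\nu_i\ge0$ is bounded, constant in the direction $e_i$, and supported in $\Sigma+\R e_i$. If $\theta\equiv1$, all the $\nu_i$ vanish.
\end{lem}

\begin{proof}
Write $Q=x'_*+[0,h]^3$. For a large integer $n$ put $a=h/n^2$, and define $\ell$ by $m\ell^{1-\alpha}=ca^3$. Choose $\kappa$, which is independent of $n$, so that $20\ell A=a$. For $j\in\{0,\dots,n^2-1\}^3$ write $j_2=nj'+j''$ with $0\le j',j''<n$, and put
\[
x'_j=x'_*+a\big(j_1+\tfrac12,\ j_2+\tfrac12,\ j_3+\tfrac12\big)+\frac a{4n}\,(j',0,j'').
\]
These points are at distance at least $a/2$ from each other, and at least $a/4$ from $\pa Q$. A \emph{row} is a set of points with fixed $(j_2,j_3)$. It is parallel to $e_0$, and the images of different rows under $\pi_0$ are at least $a/2$ apart.

The images of any two different points under $\pi_+$, or under $\pi_-$, are at least $a/(8n)$ apart. Indeed, if the pairs $(j_3,j'')$ differ, the last coordinates differ by at least $a/(4n)$. If they agree, then the sum and the difference of the first two coordinates both differ by at least $a/(4n)$. Note that $a/n\ge\ell^{1/4}/C$ and $a\ge\ell^{1/6}/C$.

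Given $\psi\in\mathcal B_\eta$, extend $v+\psi$ to $F\in C^{1,\beta}(\R^4)$ by a fixed linear extension operator. Choose $M$, independent of $n$ and of $\eta\le1$, so that $\|F\|_{C^{1,\beta}}\le M$ and $\overline\Omega_r\subset\{|x_1|<M\}$. Given also $f_j\in\mathcal E$ for each $j$, apply Proposition \ref{P:fil} with the axis translated to $x'_j$. Let $S,\rho,\sigma,P_\pm$ be the sums over $j$ of the resulting functions, and let $D=\bigcup_jD_j$. The translates of $P_0$ along one row coincide. We let $P_0$ denote the sum of \emph{one} copy for each row.

By i), iv) and the separation just checked, on $D_j$ each of these sums reduces to the function belonging to the $j$-th filament. Put
\begin{gather*}
u=v+\psi+S+\sum_iP_i,\\
e=(1-\one_D)u_+^p-(v+\psi)_+^p+\sigma-c\,\theta\one_\Sigma+\sum_i(\Delta P_i)_+ .
\end{gather*}

All the limits in the rest of the proof are for $n\to\infty$, uniformly in $\psi$ and the $f_j$. Use iii), straighten the graph of $\omega$, and integrate in $x_1$. This shows that one filament contributes at most $Ca^3\log(1/\ell)$ to $\int_{\Omega_r}S(\tilde x)|x-\tilde x|^{-3}d\tilde x$. It contributes at most $Ca^5\varsigma^{-2}$ if its axis is at distance $\varsigma\ge a$ from $x$. The supports of $S$ and of the $P_i$ avoid $B_s$, and $d$ is bounded below on them. Hence
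\begin{equation}\label{small}
[S]_r\le Ca^3\log(1/\ell)+Ca^2\to0,\qquad[P_i]_r\to0 .
\end{equation}
By ii), iii) and iv), $\|e\|\le C$. Since $|D\cap\Omega_r|\to0$, it follows from \eqref{small} that $(1-\one_D)u_+^p-(v+\psi)_+^p\to0$ in $L^1$. Test $\sigma$ with products $\zeta(x_1)\zeta'(x')$ of continuous functions. Then ii) and a Riemann sum show that $\sigma\to c\,\theta\one_\Sigma$ weak$^*$. Thus $e\to0$ weak$^*$.

By \eqref{outer}, for large $n$ the map
\[
\big(\psi,(f_j)\big)\mapsto\Big(\Psi(\psi,e),\ \big(\mathcal T(f_j,F(\cdot+(0,x'_j)))\big)\Big)
\]
sends $\mathcal B_\eta\times\prod_j\mathcal E$ into itself. It is continuous and compact, so it has a fixed point. There $\rho=\one_Du_+^p$ by v), and
\begin{align*}
\cD(u)&=\cD(v)+e+(v+\psi)_+^p+\rho-\sigma-\sum_i\Delta P_i-u_+^p\\
&=\cD(v)-c\,\theta\one_\Sigma+\sum_i(-\Delta P_i)_+ .
\end{align*}
We take $\nu_i=(-\Delta P_i)_+$. Finally $[u-v]_r\le C\eta+o(1)$ by \eqref{small}.
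\end{proof}

\begin{prop}\label{P:rem}
Every nonnegative $\mu\in L^\infty_{loc}(\overline\Omega)$ which vanishes in $\Omega\cap B_{2s}$ is removable.
\end{prop}

\begin{proof}
Let $\mathcal G$ be the set of functions $\nu$ such that $\mu+\nu$ is removable for every removable $\mu$. It is closed under sums, and under the limits of Lemma \ref{L:closed}. Its elements are removable.

Lemma \ref{L:array} with $\theta\equiv1$ shows that $c\one_\Sigma\in\mathcal G$ for every prism $\Sigma\subset\Omega'$ and every $c>0$. Taking sums and limits, we find that $\mathcal G$ contains every bounded $\nu\ge0$ which is constant in a horizontal direction and supported in $\Omega'$. This applies to the functions $\nu_i$ of Lemma \ref{L:array}. That lemma therefore gives $c\,\theta\one_\Sigma\in\mathcal G$ whenever the three sets $\Sigma+\R e_i$ lie in $\Omega'$. Letting $\theta$ tend to the characteristic function of a bounded interval $I'$, we get $c\one_{I'\times Q}\in\mathcal G$ under the same condition.

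Let $x^0\in\Omega$ with $|x^0|>2s$. Choose a frame in which $x^0=(0,0,x_3^0,x_4^0)$. The three planes through $x^0$ spanned by the $x_1$-axis and by one of the $e_i$ are horizontal. Their distance from the origin is at least $|x^0|/\sqrt2>s$. So the condition holds for all coordinate cubes $I'\times Q$ in a neighbourhood of $x^0$. The given $\mu$ is a locally bounded, almost everywhere limit of finite positive combinations of characteristic functions of such cubes. Hence $\mu\in\mathcal G$.
\end{proof}

\section{Proof of Theorem \ref{T:rel}}

Let $\mathcal S$ be the class of functions $v\ge0$ which belong to every $\cX_r$, have nonnegative defect, and whose defect is continuous and positive on $\overline\Omega$ outside a bounded set.

\begin{lem}\label{L:glue}
Let $v\in\mathcal S$ with $\cD(v)=0$ in $\Omega\cap B_{2s}$, and let $\eta>0$. For every large $r$ there is $\tilde v\in\mathcal S$ with $\cD(\tilde v)=0$ in $\Omega_r$ and
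\[
\|\tilde v-v\|_{L^1(\Omega)}+\|\tilde v-v\|_{L^\infty(\Omega\cap B_s)}<\eta .
\]
\end{lem}

\begin{proof}
Take $r>\max\{4,s\}$ such that $\cD(v)$ is continuous and positive on $\overline\Omega\setminus(-r,r)^4$. Let $\epsilon>0$ be small. By Proposition \ref{P:rem} there is $u\in\cX_{r+6}$ with $\cD(u)=0$ and $[u-v]_{r+6}\le\epsilon^2$. The constants below do not depend on $\epsilon$.

For $i=1,3,5,6$, let $\chi_i$ be a cut-off equal to $1$ on $[-r-i,r+i]^4$ and supported in $(-r-i-1,r+i+1)^4$. We take it to be a product of functions of one variable, so that it does not depend on $x_4$ near $\pa\Omega$. Let $G$ be the Green function of $\Omega$, and let $\omega$ be the Green potential of
\[
2\nabla\chi_3\cdot\nabla(u-v)+(u-v)\Delta\chi_3 .
\]
For $x,\tilde x$ in a bounded set, the standard estimates for $G$ give
\[
G(x,\tilde x)+|\nabla_{\tilde x}G(x,\tilde x)|\le\frac{C}{|x-\tilde x|^{3}}\min\Big\{1,\frac{d(x)}{|x-\tilde x|}\Big\}\le\frac{2C\,d(x)}{d(\tilde x)\,|x-\tilde x|^3}.
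\]
After an integration by parts, we get $|\omega|\le C\epsilon^2d$ in $\Omega_{r+7}$. Put $\chi'=\chi_5-\chi_1$, which equals $1$ on the support of $\nabla\chi_3$. Near the support of $\nabla\chi'$ the function $\omega$ is harmonic, and it vanishes on $\pa\Omega$. So
\[
|\Delta(\chi'\omega)-\Delta\omega|+|\chi'\omega|\le C\epsilon^2d,
\]
and both terms vanish in $\Omega_{r+1}$. Next put
\[
h=d\sum_{l=1}^4h_0(|x_l|-r),\qquad h_0(t)=t_+^3e^{2t}.
\]
Since $h_0''\ge4h_0$, we have $\Delta h\ge3h\ge0$ in each of the three domains. Moreover $h=0$ in $\Omega_r$, and $h\ge d$ outside $\Omega_{r+1}$. Define
\[
\tilde v=\chi_3u+(1-\chi_3)v+\chi'\omega-\epsilon\chi_6h .
\]
For small $\epsilon$, convexity gives in $\Omega_{r+6}$
\[
-\Delta\tilde v\ge\chi_3u_+^p+(1-\chi_3)v^p\ge\big(\chi_3u+(1-\chi_3)v\big)_+^p\ge\tilde v_+^p .
\]
In $\Omega_{r+7}\setminus\Omega_{r+6}$ we have $\cD(\tilde v)\ge\cD(v)-C\epsilon>0$. Outside $\Omega_{r+7}$ we have $\tilde v=v$. Thus $\cD(\tilde v)\ge0$ everywhere. Since $\tilde v=0$ on $\pa\Omega$, the maximum principle in $\Omega_{r+7}$ gives $\tilde v\ge0$. So $\tilde v\in\mathcal S$. Finally $\tilde v=u$ in $\Omega_r$, and the two norms of $\tilde v-v$ are at most $C\epsilon$.
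\end{proof}

\begin{proof}[\underline{Proof of Theorem \ref{T:rel}}]
The function $v_0=v$ belongs to $\mathcal S$ and is not identically zero. We may assume that $\eta<\|v\|_{L^1(\Omega)}$. Repeated use of Lemma \ref{L:glue} gives functions $v_j\in\mathcal S$ with $\cD(v_j)=0$ in $\Omega\cap B_{2(s+j)}$ and
\[
\|v_{j+1}-v_j\|_{L^1(\Omega)}+\|v_{j+1}-v_j\|_{L^\infty(\Omega\cap B_{s+j})}<2^{-j-1}\eta .
\]
They converge, uniformly on bounded subsets of $\overline\Omega$, to a function $u\ge0$ which satisfies the required estimate. It vanishes on $\pa\Omega$ and solves $-\Delta u=u^p$ in the sense of distributions. By elliptic regularity $u\in C^2(\overline\Omega)$. By the choice of $\eta$ it is not identically zero, so it is positive by the strong maximum principle.
\end{proof}

\section{Proof of Theorem \ref{T:main}, Corollary \ref{C:half} and Corollary \ref{C:int}}

We shall use the function $v_*=(1+|x|^2)^{-1/2}$. In $\R^4$ it satisfies
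\[
-\Delta v_*=(4+|x|^2)\,v_*^5>v_*^p .
\]

\begin{proof}[\underline{Proof of Theorem \ref{T:main}}]
A limit of solutions in $L^1_{loc}$ is a supersolution, by Fatou's lemma. For the converse, it suffices to approximate a supersolution $v$ in $L^1_{loc}(\Omega)$ by functions which satisfy the hypotheses of Theorem \ref{T:rel} with $s=0$.

Fix $x^0\in\Omega$. For $\lambda<1$, the function $\lambda^\alpha v(x^0+\lambda(x-x^0))$ is a supersolution in a uniform neighbourhood of $\overline\Omega$, and it tends to $v$ as $\lambda\to1$. By Jensen's inequality, mollifications and convex combinations of supersolutions are supersolutions. After mollifying and taking a convex combination with $v_*$, we may thus assume that $v$ is smooth and positive on $\overline\Omega$.

For $n\ge1$ put $b=nd$ and $v_n=vb/(v+b)$. Then $v_n\in C^2(\overline\Omega)$, $v_n=0$ on $\pa\Omega$, $0<v_n<v$ in $\Omega$, and $v_n\uparrow v$. Since $\Delta b\le0$,
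\begin{align*}
-\Delta v_n&=\frac{-b^2\Delta v-v^2\Delta b}{(v+b)^2}+\frac{2|b\nabla v-v\nabla b|^2}{(v+b)^3}\\
&\ge v_n^2v^{p-2}+\frac{2|b\nabla v-v\nabla b|^2}{(v+b)^3}.
\end{align*}
The first term is larger than $v_n^p$ in $\Omega$, and the second is positive on $\pa\Omega$. Hence $\cD(v_n)>0$ on $\overline\Omega$, as required.
\end{proof}

\begin{proof}[\underline{Proof of Corollary \ref{C:half}}]
Let $N=4$, and let $u_j$ be solutions converging to $v_*$. The function $v_*$ is strictly decreasing in $x_4>0$. So, for large $j$, the solution $u_j$ is not nondecreasing in $x_4$ on $\{0<x_4<c\}$, and in the slab it is not symmetric. Since $u_j>0$ in $\Omega$ and $u_j=0$ on $\{x_4=0\}$, the derivative $\pa_{x_4}u_j$ also takes positive values in $\{0<x_4<c\}$. For $N>4$ we let $u_j$ be independent of the additional horizontal variables.
\end{proof}

\begin{proof}[\underline{Proof of Corollary \ref{C:int}}]
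Let again $u_j\to v_*$. If $\int_B\Theta(u_j)$ were bounded, the functions $u_j^p$ would be equi-integrable on $B$. Then $v_*$ would solve the equation in $B$, which it does not.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCN} H. Berestycki, L. Caffarelli, L. Nirenberg, \emph{Further qualitative properties for elliptic equations in unbounded domains}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 25 (1997), 69--94.

\bibitem{BE} G. Bianchi, H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991), 18--24.

\bibitem{Bu} G. A. Burnett, \emph{The high-frequency limit in general relativity}, J. Math. Phys. 30 (1989), 90--96.

\bibitem{CLZ} Z. Chen, C.-S. Lin, W. Zou, \emph{Monotonicity and nonexistence results to cooperative systems in the half space}, J. Funct. Anal. 266 (2014), 1088--1105.

\bibitem{CM} D. Cioranescu, F. Murat, \emph{A strange term coming from nowhere}, in: Topics in the Mathematical Modelling of Composite Materials, Birkh\"auser, 1997, 45--93.

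\bibitem{DS} L. Damascelli, B. Sciunzi, \emph{Monotonicity of the solutions of some quasilinear elliptic equations in the half-plane, and applications}, Differential Integral Equations 23 (2010), 419--434.

\bibitem{Da1} E. N. Dancer, \emph{Some notes on the method of moving planes}, Bull. Austral. Math. Soc. 46 (1992), 425--434.

\bibitem{Da2} E. N. Dancer, \emph{New solutions of equations on $\R^n$}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 30 (2001), 535--563.

\bibitem{DMP} M. del Pino, M. Musso, F. Pacard, \emph{Bubbling along boundary geodesics near the second critical exponent}, J. Eur. Math. Soc. 12 (2010), 1553--1605.

\bibitem{DFP} L. Dupaigne, A. Farina, T. Petitt, \emph{Liouville-type theorems for the Lane--Emden equation in the half-space and cones}, J. Funct. Anal. 284 (2023).

\bibitem{DSS} L. Dupaigne, B. Sirakov, Ph. Souplet, \emph{A Liouville-type theorem for the Lane--Emden equation in a half-space}, Int. Math. Res. Not. (2022); arXiv:2003.11466.

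\bibitem{Fa} A. Farina, \emph{On the classification of solutions of the Lane--Emden equation on unbounded domains of $\R^N$}, J. Math. Pures Appl. 87 (2007), 537--561.

\bibitem{FS0} A. Farina, B. Sciunzi, \emph{Qualitative properties and classification of nonnegative solutions to $-\Delta u=f(u)$ in unbounded domains when $f(0)<0$}, Rev. Mat. Iberoam. 32 (2016); arXiv:1405.3428.

\bibitem{FS} A. Farina, B. Sciunzi, \emph{Monotonicity and symmetry of nonnegative solutions to $-\Delta u=f(u)$ in half-planes and strips}, Adv. Nonlinear Stud. 17 (2017); arXiv:1701.04720.

\bibitem{GS} B. Gidas, J. Spruck, \emph{A priori bounds for positive solutions of nonlinear elliptic equations}, Comm. Partial Differential Equations 6 (1981), 883--901.

\bibitem{HZZ} L.-H. Huang, Y. Zhou, W. Zou, \emph{Classification of bounded nonnegative solutions to semilinear elliptic equations in a half-space}, arXiv:2612.39144.

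\bibitem{LS} Y. Li, Ph. Souplet, \emph{Liouville theorem for monotone solutions of the Lane--Emden system in a half-space}, arXiv:2611.02113.

\bibitem{Luo} Y. Luo, \emph{On Dancer-type solutions for the Lane--Emden equation via semivirial-vanishing geometry}, arXiv:2606.01692.

\bibitem{MM} A. Malchiodi, M. Montenegro, \emph{Boundary concentration phenomena for a singularly perturbed elliptic problem}, Comm. Pure Appl. Math. 55 (2002), 1507--1568.

\bibitem{Na} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954), 383--396.

\bibitem{PQS} P. Pol\'a\v cik, P. Quittner, Ph. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems, I}, Duke Math. J. 139 (2007), 555--579.

\bibitem{QWW} Z. Qian, S. Wang, J. Wei, \emph{On nonnegative solutions of semilinear elliptic equations in half spaces}, arXiv:2612.35068.

\bibitem{SV} B. Sciunzi, D. Vuono, \emph{Monotonicity and Liouville-type theorems for semilinear elliptic problems in the half space}, arXiv:2510.01865.

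\bibitem{Zou} H. Zou, \emph{Symmetry of positive solutions of $\Delta u+u^p=0$ in $\R^n$}, J. Differential Equations 120 (1995), 46--88.

\end{thebibliography}

\end{document}
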